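\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pat}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Aperiodicity of optimal ball packings]{Aperiodicity and local complexity of optimal ball packings in hyperbolic space}
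\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 2$. Bowen and Radin proved that, for all but countably many~$r$, no densest packing of $\HH^n$ by balls of radius~$r$ is periodic, but their proof does not identify any such radius. We show that every $r$ with $\cosh r$ transcendental has this property, for instance $r=1$. For these radii we also rule out packings with finitely many local configurations, periodic or not: in a densest packing, the distances between centers take infinitely many values in $[2r,4r]$. The corresponding statements hold for thinnest coverings. The main tool is a deformation of invariant random triangulations of~$\HH^n$ which changes the edge lengths but not the number of vertices per unit volume.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $n\geq 2$, and denote by $G$ the isometry group of the real hyperbolic space~$\HH^n$ of curvature~$-1$. This paper is about the densest packings and the thinnest coverings of $\HH^n$ by balls of a given radius $r>0$. We show that the arithmetic nature of~$r$ limits how regular they can be.

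\subsection{Optimal packings and coverings}

A definite proportion of the volume of a large ball of~$\HH^n$ lies near its boundary, so density cannot be defined satisfactorily by exhaustion. We use the framework of Bowen and Radin \cite{BR1,BR2}, where density is attached to an invariant probability measure on the space of configurations.

By a \emph{process} we mean a random locally finite subset $X$ of~$\HH^n$ whose law is $G$-invariant and whose \emph{intensity} $\lambda(X)$ is finite. The intensity is defined by
$$\EE\,\#(X\cap B)=\lambda(X)\vol(B)$$
for all Borel sets $B\subset\HH^n$.

\begin{definition}
A process $X$ is an \emph{$r$-packing} if almost surely any two of its points are at distance $\geq 2r$. It is an \emph{$r$-covering} if almost surely every point of~$\HH^n$ is at distance $\leq r$ from~$X$. An $r$-packing is \emph{optimal} if its intensity is maximal among $r$-packings, and an $r$-covering is \emph{optimal} if its intensity is minimal among $r$-coverings.
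\end{definition}

The density is the intensity multiplied by the volume of a ball of radius~$r$. Optimal packings exist for every~$r$ by \cite{BR1}, and so do optimal coverings (Remark~\ref{rem:existence}). Requiring invariance only under orientation-preserving isometries would change nothing below, since one can apply a reflection with probability~$1/2$.

Let $\Gamma$ be a lattice of~$G$ and $P\subset\HH^n$ a finite union of $\Gamma$-orbits. If $g$ is chosen uniformly in $G/\Gamma$, then $g\cdot P$ is a process. We call such processes \emph{periodic}; their density is the usual one, computed in a fundamental domain.

\subsection{Explicit aperiodic radii}

In~$\HH^2$, the vertices of the regular triangulations give optimal periodic packings for a discrete sequence of radii (Section~\ref{subsec:tight}), and Bowen \cite{Bow1} proved that periodic packings approach the optimal density at every radius. Nevertheless, in each dimension, the set of radii admitting an optimal periodic packing is at most countable. This is the main theorem of \cite{BR1}.

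That theorem is proved by counting, and it leaves open the problem of exhibiting a radius for which no optimal packing is periodic (see \cite{BR2,Rad} for background). As far as we know, no such radius has been given, in any dimension. We prove the following.

\begin{theorem}\label{thm:periodic}
If $\cosh r$ is transcendental, then no periodic $r$-packing and no periodic $r$-covering of~$\HH^n$ is optimal. This applies to every algebraic number $r>0$.
\end{theorem}

The last sentence follows from the Hermite--Lindemann theorem, by which $e^r$ is transcendental for algebraic $r\neq 0$. In particular, \emph{no densest packing of $\HH^n$ by balls of radius~$1$ is periodic}.

\subsection{Local complexity}

It is natural to compare the optimal packings of~$\HH^n$ with aperiodic tilings such as Penrose's, as in \cite{Rad}. These tilings are assembled from finitely many local configurations. A set $P\subset\HH^n$ is said to have \emph{finite local complexity} if, for each $L>0$, the sets $P\cap B(x,L)$ with $x\in P$ fall into finitely many congruence classes. In that case all the sets
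$$\Dist_L(P):=\{d(x,y)~|~x,y\in P,\ 0<d(x,y)\leq L\}$$
are finite. Theorem~\ref{thm:periodic} is a special case of the next result, which shows that optimal packings are in general less regular than such tilings.

\begin{theorem}\label{thm:ilc}
Suppose that $\cosh r$ is transcendental.
\begin{enumerate}
\item If $X$ is an optimal $r$-packing of~$\HH^n$, then $\Dist_{4r}(X)$ is almost surely infinite.
\item If $X$ is an optimal $r$-covering of~$\HH^n$, then $\Dist_{2r}(X)$ is almost surely infinite.
\end{enumerate}
\end{theorem}

Thus, for these radii, the orbit closure of a configuration of finite local complexity never carries an optimal process. To our knowledge this was not known even for generic~$r$.

Theorem~\ref{thm:ilc} follows in turn from a statement which also gives information when $\cosh r$ is algebraic.

\begin{theorem}\label{thm:finite}
For any $k\geq 1$ there is a set $E_{n,k}\subset(0,+\infty)$ such that
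\begin{itemize}
\item $E_{n,k}$ has finitely many points in each bounded interval;
\item $\cosh r$ is algebraic for all $r\in E_{n,k}$;
\item if $r\notin E_{n,k}$, then any optimal $r$-packing $X$ satisfies $\#\Dist_{4r}(X)>k$ almost surely, and any optimal $r$-covering $X$ satisfies $\#\Dist_{2r}(X)>k$ almost surely.
\end{itemize}
\end{theorem}

Some radii do have to be excluded (Section~\ref{subsec:tight}). We do not determine exactly which ones, nor do we compute any new optimal density.

\subsection{Deformations of random triangulations}

The proof for packings runs as follows. If the centers determine only finitely many short distances, then they are the vertices of a triangulation of~$\HH^n$ with finitely many edge lengths. The condition that the simplices fit together is semialgebraic over~$\Q$ in the hyperbolic cosines of these lengths. Unless $\cosh r$ belongs to a finite set of algebraic numbers, we can therefore deform the triangulation so as to separate all tangent balls. The deformation does not change the intensity (Proposition~\ref{prop:intensity}), and the room that it creates can be used to insert more balls (Proposition~\ref{prop:slack}).

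Several of these ideas have precedents. The use of slack to contradict optimality goes back to \cite{BR1}; see \cite{Bow2} for the relation between optimality and local modifications. Sadun and Williams \cite{SW} deform Euclidean tilings of finite local complexity by solving finitely many equations on the shapes of the tiles. The invariance of the intensity rests on a cancellation in the Schl\"afli formula, which Besson, Courtois, and Gallot \cite{BCG} used on closed manifolds to show that the volume of a representation is locally constant. Finally, a different arithmetic obstruction to periodicity, for polygonal tiles of~$\HH^2$, is due to Margulis and Mozes \cite{MM}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} gathers some facts on mass transport and Delaunay triangulations. Section~\ref{sec:slack} shows that a packing or covering with slack is not optimal. We construct the deformations in Section~\ref{sec:deform} and compute their intensity in Section~\ref{sec:intensity}. The three theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:ex} discusses the hypotheses on examples.

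\section{Preliminary results}\label{sec:prelim}

We view $\HH^n$ as one sheet of the hyperboloid $\{\langle x,x\rangle=-1\}$ in $\R^{n,1}$, so that $\langle x,y\rangle=-\cosh d(x,y)$. We fix a point $o\in\HH^n$, with stabilizer $K\subset G$. The group~$G$ is unimodular. We normalize its Haar measure so that it projects to the volume of~$\HH^n$ under $g\mapsto g\cdot o$, and we give $K$ its Haar probability measure. A subset of~$\HH^n$ is \emph{$R$-dense} if every point of~$\HH^n$ is at distance $\leq R$ from it.

\subsection{Mass transport}

The following is the mass transport principle, in the form introduced by Benjamini and Schramm \cite{BS}.

\begin{lemma}\label{lem:mtp}
Let $\Theta$ be a Radon measure on $\HH^n\times\HH^n$, invariant under the diagonal action of~$G$. Then $\Theta(B\times\HH^n)=\Theta(\HH^n\times B)$ for every ball~$B$.
\end{lemma}

\begin{proof}
By Tonelli's theorem and unimodularity,
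\begin{align*}
\vol(B)\,\Theta(B\times\HH^n)&=\int_G\Theta(B\times gB)\dd g\\
&=\int_G\Theta(g^{-1}B\times B)\dd g=\vol(B)\,\Theta(\HH^n\times B).\qedhere
\end{align*}
\end{proof}

In our applications an invariant random configuration moves mass by an equivariant rule, and $\Theta(B\times B')$ is the expected mass sent from $B$ to~$B'$. The lemma says that, per unit volume, the expected mass sent equals the expected mass received.

\subsection{Two remarks on optimal processes}

For every $T>0$ there is a process of positive intensity whose points are pairwise at distance $>T$: take a Poisson process and erase all points that have another point within distance~$T$. We call such a process \emph{$T$-sparse}.

\begin{lemma}\label{lem:saturated}
An optimal $r$-packing is almost surely $2r$-dense.
\end{lemma}

\begin{proof}
Let $X$ be an optimal $r$-packing and $Y$ an independent $2r$-sparse process. Then $X\cup\{y\in Y\,|\,d(y,X)>2r\}$ is an $r$-packing of intensity
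$$\lambda(X)+\lambda(Y)\,\PP\big(d(o,X)>2r\big).$$
Hence $d(o,X)\leq 2r$ almost surely. By invariance the same holds simultaneously at all points of a countable dense set, and so everywhere.
\end{proof}

\begin{remark}\label{rem:existence}
Optimal $r$-coverings exist. Indeed, a minimizing sequence has bounded intensity, hence is tight as a sequence of random counting measures. Giving mass $\geq 1$ to every closed ball of radius~$r$ is a closed condition in the vague topology, and the intensity is lower semicontinuous. The support of any limit is therefore an optimal $r$-covering.
\end{remark}

\subsection{Delaunay triangulations}\label{subsec:delaunay}

We use the following classical construction; see \cite{DeB}, or \cite[App.\,B]{GK}.

\begin{fact}\label{fact:delaunay}
Let $P\subset\HH^n$ be locally finite and $R$-dense. The convex hulls of the nonempty sets $P\cap\partial B$, where $B$ ranges over the open balls disjoint from~$P$, are the cells of a locally finite, face-to-face decomposition of~$\HH^n$ into compact convex polytopes, with vertex set~$P$.
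\end{fact}

The balls $B$ have radius $\leq R$. Given a total order on~$P$, we subdivide the cells by induction on their dimension, coning each cell from its least vertex over the facets that do not contain this vertex. The result is a geodesic triangulation of~$\HH^n$ with vertex set~$P$, with two properties.
\begin{enumerate}
\item[(D1)] The vertices of each simplex lie in a closed ball of radius~$R$. In particular, all edge lengths belong to $\Dist_{2R}(P)$.
\item[(D2)] If the points of $P$ are pairwise at distance $\geq 2r$, then any two points $x,y\in P$ at distance exactly $2r$ are joined by an edge.
\end{enumerate}
For (D2), note that every point other than~$y$ of the closed ball with diameter $[x,y]$ is at distance $<2r$ from~$x$. This ball thus meets $P$ only in $x$ and~$y$, and $[x,y]$ is a cell.

When $P$ is a process, we order its points by independent uniform labels in $[0,1]$. This gives a random triangulation with $G$-invariant law.

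\subsection{Two elementary lemmas}

The first lemma is the standard polynomial bound for sets with few distances.

\begin{lemma}\label{lem:kdist}
A subset $Q$ of~$\HH^n$ in which the distance between distinct points takes at most $k$ values has at most $\binom{n+1+k}{k}$ elements.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_j$ be these values, with $j\leq k$. For $x\in Q$, the polynomial $v\mapsto\prod_{i=1}^j(\langle x,v\rangle+\cosh\ell_i)$ vanishes on $Q\smallsetminus\{x\}$ but not at~$x$. These polynomials are thus linearly independent, and they have degree $\leq k$ in $n+1$ variables.
\end{proof}

\begin{lemma}\label{lem:hull}
If the vertices of a simplex lie in a closed ball of radius~$s$, then every point of the simplex is at distance $\leq s$ from some vertex.
\end{lemma}

\begin{proof}
Let $z$ be the center of the ball and $p$ a point of the simplex. We may assume that $p$ is neither $z$ nor a vertex. The vertices cannot all lie in the open half-space which contains~$z$ and is bounded by the hyperplane orthogonal to $[p,z]$ at~$p$. Some vertex $x$ therefore satisfies $\widehat{xpz}\geq\pi/2$, and then $d(p,x)\leq d(z,x)\leq s$.
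\end{proof}

\section{Collapsing maps and configurations with slack}\label{sec:slack}

The aim of this section is to show that the optimal intensities are strictly decreasing functions of the radius.

\begin{proposition}\label{prop:slack}
Let $r,s>0$.
\begin{enumerate}
\item If $s>r$ and $X$ is an $s$-packing, then there is an $r$-packing of intensity $>\lambda(X)$.
\item If $s<r$ and $X$ is an $s$-covering, then there is an $r$-covering of intensity $<\lambda(X)$.
\end{enumerate}
\end{proposition}

We pull back the packing, or push forward the covering, by a map which collapses some balls and has Lipschitz constant close to~$1$. Maps of this kind are used at small scale in \cite[\S\,4.6]{GK} to modify optimal Lipschitz maps.

\begin{lemma}\label{lem:collapse}
Let $C>1$ and $a>0$, and set $T:=Ca/(C-1)$. To any set $Y\subset\HH^n$ whose points are pairwise at distance $>2T$ one can associate, $G$-equivariantly, a surjective $C$-Lipschitz map $\Psi_Y:\HH^n\to\HH^n$ which
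\begin{itemize}
\item moves every point by at most~$a$;
\item sends the closed ball $\overline{B}(y,a)$ to~$y$, for each $y\in Y$;
\item maps the complement of these balls bijectively onto $\HH^n\smallsetminus Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\psi(\rho):=\max(0,C(\rho-a))$ for $0\leq\rho\leq T$. Then $\psi(T)=T$ and $\rho-a\leq\psi(\rho)\leq\rho$. In polar coordinates on each ball $\overline{B}(y,T)$, let $\Psi_Y(\rho,\omega):=(\psi(\rho),\omega)$. Elsewhere let $\Psi_Y$ be the identity. In these balls the map stretches radial directions by at most~$C$, and spherical directions by $\sinh\psi(\rho)/\sinh\rho\leq 1$. Hence it is $C$-Lipschitz. The other properties are clear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slack}]
In each case we choose $C$ and~$a$, take a $2T$-sparse process $Y$ independent of~$X$, and write $\Psi=\Psi_Y$.

(1) Take $C=s/r$ and $a=2r$, and set $X':=\Psi^{-1}(X)\cup Y$. Almost surely $X\cap Y=\emptyset$, so $\Psi$ is a bijection from $\Psi^{-1}(X)$ to~$X$. Two points of $\Psi^{-1}(X)$ are at distance $\geq 2s/C=2r$ from each other, and at distance $>2r$ from~$Y$. Two points of~$Y$ are at distance $>2T>2r$. Thus $X'$ is an $r$-packing. Let each $x\in X$ send a unit mass to $\Psi^{-1}(x)$. Lemma~\ref{lem:mtp} gives $\lambda(X')=\lambda(X)+\lambda(Y)$.

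(2) Take $C=r/s$ and $a=3s$, and set $X':=\Psi(X)$. This set is locally finite because $\Psi$ has bounded displacement, and $r$-dense because $\Psi$ is surjective and $C$-Lipschitz. For $y\in Y$, the ball $\overline{B}(y,3s)$ contains two disjoint closed balls of radius~$s$, hence at least two points of~$X$. Let each $x\in X$ send a unit mass to~$\Psi(x)$. Every point of~$X'$ receives at least~$1$, and every point of $Y\subset X'$ receives at least~$2$. Lemma~\ref{lem:mtp} gives $\lambda(X)\geq\lambda(X')+\lambda(Y)$.
\end{proof}

\section{Deforming a triangulation with finitely many edge lengths}\label{sec:deform}

We now consider geodesic triangulations of~$\HH^n$ whose edges are colored by $\{1,\dots,k\}$, the length of an edge depending only on its color. The lengths are recorded by a vector $c\in(1,+\infty)^k$: edges of color~$i$ have length $\arccosh c_i$.

\subsection{Patterns}

A \emph{type} is a coloring $\tau$ of the two-element subsets of $\{0,\dots,n\}$. Let $M_\tau(c)$ be the symmetric matrix of size $n+1$ with diagonal entries $-1$ and off-diagonal entries $-c_{\tau(\{i,j\})}$. It is the Gram matrix of the vertices of a nondegenerate $n$-simplex of~$\HH^n$ if and only if it has signature $(n,1)$. In that case we denote by $\Delta_\tau(c)$ this simplex, which is unique up to isometry, and by $\theta_\tau(c)\in(0,\pi)$ its dihedral angle along the face with vertices $2,\dots,n$. The matrix $N=M_\tau(c)^{-1}$ is the Gram matrix of inward normals to the facets, so
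\begin{equation}\label{eqn:cos}
\cos\theta_\tau(c)=-\frac{N_{01}}{\sqrt{N_{00}N_{11}}}.
\end{equation}

In a colored triangulation, every $n$-simplex with an ordering of its vertices has a type. Given an $(n-2)$-face~$e$, list the $n$-simplices containing~$e$, and order the vertices of each so that those of~$e$ come last. We call the resulting sequence of types a \emph{wheel} of the triangulation.

\begin{definition}
A \emph{pattern} $\Pat$ consists of a number $k$ of colors, a set of types, and a finite set of finite sequences of these types, called its wheels. A colored triangulation \emph{follows $\Pat$ at~$c$} if its edge lengths are given by~$c$ and all its types and wheels belong to~$\Pat$.

We let $V_\Pat$ be the set of $c\in(1,+\infty)^k$ such that $M_\tau(c)$ has signature $(n,1)$ for every type $\tau$ of~$\Pat$, and such that
\begin{equation}\label{eqn:wheel}
\prod_{j=1}^m\exp\big(\sqrt{-1}\,\theta_{\tau_j}(c)\big)=1
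\end{equation}
for every wheel $(\tau_1,\dots,\tau_m)$ of~$\Pat$.
\end{definition}

A subset of~$\R^m$ is \emph{$\Q$-semialgebraic} if it is a finite Boolean combination of sets $\{p>0\}$ with $p\in\Q[x_1,\dots,x_m]$. By the Tarski--Seidenberg theorem, any set defined from such sets by a first-order formula is again $\Q$-semialgebraic (see \cite{BCR}). In view of \eqref{eqn:cos}, and since $\sin\theta_\tau>0$, the set $V_\Pat$ is $\Q$-semialgebraic.

\subsection{The deformed triangulation}

We call a map between two $n$-simplices of~$\HH^n$ \emph{straight} if it is the radial projection to~$\HH^n$ of a linear map of~$\R^{n,1}$ sending the vertices of the first bijectively to those of the second. Its restriction to a face depends only on the images of the vertices of that face.

\begin{proposition}\label{prop:deform}
Let $(c(t))_{t\in[0,1]}$ be a continuous path in~$V_\Pat$, and let $C>1$. There exists $\varepsilon>0$ with the following property. For any triangulation $\T$ following $\Pat$ at~$c(0)$ and any $t\in[0,\varepsilon]$, there is a $C$-bi-Lipschitz homeomorphism $f_t$ of~$\HH^n$, straight on each $n$-simplex of~$\T$, such that $f_t(\T)$ follows $\Pat$ at~$c(t)$. It is unique up to postcomposition with an isometry.
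\end{proposition}

\begin{proof}
By a \emph{gallery} we mean a finite sequence of $n$-simplices of~$\T$ in which consecutive terms meet along a facet. Any two $n$-simplices are joined by a gallery. A homeomorphism as in the statement sends adjacent simplices to opposite sides of the image of their common facet. It is therefore determined by its restriction to one simplex, which proves uniqueness.

\smallskip
\noindent$\bullet$ \textbf{Construction.}
Fix an $n$-simplex of~$\T$, and place a copy of it in~$\HH^n$ with the edge lengths given by~$c(t)$. Along any gallery starting at this simplex, place the deformed simplices one after the other, each on the other side of the facet that it shares with its predecessor.

Consider the gallery that goes once around an $(n-2)$-face. The sum of the deformed dihedral angles is continuous in~$t$, lies in $2\pi\Z$ by \eqref{eqn:wheel}, and equals $2\pi$ at $t=0$. Hence it equals $2\pi$ for all~$t$, and the placement closes up along this gallery. Since $\HH^n$ is simply connected, any closed gallery can be made trivial by inserting and deleting such loops and backtracks: take a null-homotopy in general position with respect to~$\T$. So each $n$-simplex has a well-defined placement.

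Two $n$-simplices with a common face are joined by a gallery of simplices containing that face. The straight maps from the simplices to their placements therefore agree on common faces. They define a continuous map $f_t:\HH^n\to\HH^n$.

\smallskip
\noindent$\bullet$ \textbf{Local control.}
There are finitely many shapes of simplices, so their diameters are bounded above and their volumes are bounded below. Hence an open ball of radius~$1$ meets at most $m_0$ of the $n$-simplices of~$\T$, where $m_0$ depends only on $\Pat$ and~$c(0)$. Let $p$ be a point of an $n-$simplex $\Delta$ of type~$\tau$. Using paths in general position inside $B(p,1)$, we see that any $n$-simplex $\Delta'$ meeting $B(p,1)$ is joined to~$\Delta$ by a gallery of length $\leq m_0$.

For each type, fix a model of $\Delta_\tau(c(t))$ in~$\HH^n$ depending continuously on~$t$. After composing with isometries at the source and at the target, we may assume that $\Delta$ and $f_t(\Delta)$ are the models at times $0$ and~$t$. The vertices of $f_t(\Delta')$ then depend only on~$t$ and on the types and facet identifications along the gallery. There are finitely many possibilities for these data. For each of them the vertices depend continuously on~$t$, and at $t=0$ they are the vertices of~$\Delta'$. Thus the linear map defining $f_t|_{\Delta'}$ tends to the identity as $t\to 0$, uniformly in $\T$, $p$, and~$\Delta'$.

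In the Klein model, $B(p,1)$ is now a convex subset of a fixed compact set. On this subset $f_t-\mathrm{id}$ is continuous, and its restriction to each simplex is smooth and tends uniformly to~$0$ in the $\mathcal{C}^1$ norm. By convexity, both the supremum norm and the Euclidean Lipschitz constant of $f_t-\mathrm{id}$ on $B(p,1)$ tend uniformly to~$0$. It follows that there exists $\varepsilon>0$, independent of $\T$ and~$p$, such that for $t\leq\varepsilon$ the restriction of $f_t$ to $B(p,1)$ is $C$-bi-Lipschitz for the hyperbolic metric.

\smallskip
\noindent$\bullet$ \textbf{Global control.}
For $t\leq\varepsilon$, the map $f_t$ is a local homeomorphism by invariance of domain. Pull back the hyperbolic structure by~$f_t$. The resulting length metric is within a factor~$C$ of the original one, hence is complete. The developing map of a complete, simply connected hyperbolic manifold is an isometry onto~$\HH^n$. Therefore $f_t$ is a $C$-bi-Lipschitz homeomorphism.
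\end{proof}

\section{Invariance of the intensity}\label{sec:intensity}

The map $f_t$ is defined only up to isometry and does not preserve the volume. In this section we turn the deformed vertex set into a process, and show that the changes of volume cancel on average.

\begin{proposition}\label{prop:intensity}
In the setting of Proposition~\ref{prop:deform}, assume that the path $c(\cdot)$ is of class~$\mathcal{C}^1$. Let $\T$ be a random colored triangulation with $G$-invariant law, following $\Pat$ at~$c(0)$, and let $X$ be its vertex set. For each $t\in[0,\varepsilon]$ there is a process $X_t$ such that
\begin{enumerate}
\item any $G$-invariant measurable property that holds almost surely for $f_t(X)$ holds almost surely for~$X_t$;
\item $\lambda(X_t)=\lambda(X)$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the deformed process}

Let $J_t$ be the Jacobian of~$f_t$. It is defined in the interior of the $n$-simplices, hence almost surely at any given point. It takes values in $[C^{-n},C^n]$ and does not depend on the choice of~$f_t$. Set
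$$Z(t):=\EE\,J_t(o).$$

Let $\Phi\geq 0$ be a measurable function on the space of locally finite subsets of~$\HH^n$. For such a subset $P$ and for $p=g\cdot o$, set
$$\widehat{\Phi}(P,p):=\int_K\Phi\big((g\kappa)^{-1}P\big)\dd\kappa .$$
This does not depend on the choice of~$g$, and $\widehat{\Phi}(hP,hp)=\widehat{\Phi}(P,p)$ for all $h\in G$. The formula
\begin{equation}\label{eqn:mu}
\mu_t(\Phi):=\frac{1}{Z(t)}\,\EE\Big[J_t(o)\,\widehat{\Phi}\big(f_t(X),f_t(o)\big)\Big]
\end{equation}
thus defines a probability measure which does not depend on the choice of~$f_t$. Since the law of~$\T$ is invariant, we may replace $o$ by any other point in \eqref{eqn:mu}. Let $X_t$ be a random set with law~$\mu_t$. It clearly satisfies Proposition~\ref{prop:intensity}.(1).

\begin{lemma}\label{lem:invariant}
The measure $\mu_t$ is $G$-invariant, and $\lambda(X_t)=\lambda(X)/Z(t)$.
\end{lemma}

\begin{proof}
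We drop $t$ from the notation $f_t$, $J_t$, $\mu_t$, $Z(t)$. Let $\Phi\geq 0$ be bounded, and let $\chi\geq 0$ be a continuous, compactly supported function on~$G$ with integral~$1$. For $p=g\cdot o$ and $q=g'\cdot o$, set
$$W(P,p,q):=\int_K\int_K\chi\big((g\kappa)^{-1}g'\kappa'\big)\,\Phi\big((g'\kappa')^{-1}P\big)\dd\kappa\dd\kappa' .$$
This function is bounded and invariant under the diagonal action of~$G$. We apply Lemma~\ref{lem:mtp} to the measure
$$\EE\Big[J(x)\,J(y)\,W\big(f(X),f(x),f(y)\big)\Big]\dd x\dd y .$$
By the change of variables $q=f(y)$, its first marginal has constant density
$$Z\int_G\chi(a)\,\mu(\Phi\circ a^{-1})\dd a.$$
By the change of variables $p=f(x)$ and unimodularity, its second marginal has constant density $Z\,\mu(\Phi)$. Therefore
\begin{equation}\label{eqn:conv}
\mu(\Phi)=\int_G\chi(a)\,\mu(\Phi\circ a^{-1})\dd a .
\end{equation}
For $b\in G$, apply \eqref{eqn:conv} first to $\Phi\circ b$ and~$\chi$, then to $\Phi$ and $\chi(\,\cdot\,b)$:
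$$\mu(\Phi\circ b)=\int_G\chi(a)\,\mu(\Phi\circ ba^{-1})\dd a=\int_G\chi(ab)\,\mu(\Phi\circ a^{-1})\dd a=\mu(\Phi).$$
Thus $\mu$ is invariant.

Next, let $v$ be the volume of a ball of radius~$1$. Let each $x\in X$ spread mass with density $J(y)$ on the set $\{y\,|\,d(f(x),f(y))<1\}$. Each point of~$X$ sends a total mass~$v$. By \eqref{eqn:mu}, the expected density received at~$y$ is
$$\EE\Big[J(y)\ \#\big(f(X)\cap B(f(y),1)\big)\Big]=Z\,\lambda(X_t)\,v .$$
Lemma~\ref{lem:mtp} gives $\lambda(X)\,v=Z\,\lambda(X_t)\,v$.
\end{proof}

\subsection{The mean Jacobian}

We recall the Schl\"afli formula (see \cite{Mil}).

\begin{fact}\label{fact:schlafli}
For a $\mathcal{C}^1$ family $(\Delta_t)$ of compact $n$-simplices of~$\HH^n$,
$$\frac{\mathrm{d}}{\mathrm{d}t}\vol(\Delta_t)=-\frac{1}{n-1}\sum_e\vol_{n-2}(e_t)\,\frac{\mathrm{d}\theta_e}{\mathrm{d}t},$$
where $e$ ranges over the $(n-2)$-faces and $\theta_e$ is the dihedral angle along~$e$. For $n=2$, the volume of a vertex is~$1$ by convention.
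\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:intensity}]
Since $Z(0)=1$, Lemma~\ref{lem:invariant} reduces the proof to showing that $Z$ is constant.

We locate each simplex of~$\T$, of any dimension, at the radial projection to~$\HH^n$ of the sum of its vertices. For a type~$\tau$, let $\lambda_\tau$ be the expected number of ordered $n$-simplices of type~$\tau$ per unit volume, divided by $(n+1)!$. Let each $n$-simplex spread mass over itself with density~$J_t$. Lemma~\ref{lem:mtp} gives
$$Z(t)=\sum_\tau\lambda_\tau\vol\big(\Delta_\tau(c(t))\big).$$
The sum is finite, so $Z$ is of class $\mathcal{C}^1$ and may be differentiated term by term.

For an $n$-simplex $\Delta$ of~$\T$ and an $(n-2)$-face $e$ of~$\Delta$, let $\theta_{\Delta,e}(t)$ be the dihedral angle of $f_t(\Delta)$ along~$f_t(e)$. Let $\Delta$ send to~$e$ the signed mass
$$w(\Delta,e):=\vol_{n-2}\big(f_t(e)\big)\,\theta'_{\Delta,e}(t).$$
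For fixed~$t$ these masses take finitely many values, so Lemma~\ref{lem:mtp} applies to their positive and negative parts, with finite totals. By Fact~\ref{fact:schlafli}, the expected mass sent per unit volume is $-(n-1)\,Z'(t)$. On the other hand, $\sum_{\Delta\supset e}\theta_{\Delta,e}(t)=2\pi$ for all~$t$, so each face~$e$ receives a total mass~$0$. Hence $Z'(t)=0$.
\end{proof}

\section{Algebraicity of the exceptional radii}\label{sec:proof}

\subsection{The critical values of a pattern}

To a pattern~$\Pat$ we associate two subsets of $(1,+\infty)\times V_\Pat$, in which the first coordinate $u$ plays the role of $\cosh r$.
\begin{itemize}
\item The set $S^+_\Pat$ consists of the pairs $(u,c)$ with $c_i\geq 2u^2-1$ for all~$i$. This means that all edge lengths are $\geq 2\arccosh u$.
\item The set $S^-_\Pat$ consists of the pairs $(u,c)$ such that, for every type $\tau$ of~$\Pat$, the vertices of $\Delta_\tau(c)$ lie in a closed ball of radius $\arccosh u$.
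\end{itemize}
Both sets are $\Q$-semialgebraic. For $S^-_\Pat$, write the center of the ball in the basis formed by the vertices. The condition on~$\tau$ becomes the existence of $z\in\R^{n+1}$ with ${}^t\!z\,M_\tau(c)\,z=-1$ such that all entries of $-M_\tau(c)\,z$ lie in $(0,u]$.

Let $U^+_\Pat$ be the set of values taken by~$u$ at its local maxima on~$S^+_\Pat$, and $U^-_\Pat$ the set of values taken by~$u$ at its local minima on~$S^-_\Pat$. These extrema need not be strict.

\begin{lemma}\label{lem:critical}
The sets $U^+_\Pat$ and $U^-_\Pat$ are finite and consist of algebraic numbers.
\end{lemma}

\begin{proof}
Each element of $U^\pm_\Pat$ is the extremum of~$u$ on the intersection of $S^\pm_\Pat$ with a Euclidean ball of rational center and radius. Hence $U^\pm_\Pat$ is countable. It is also $\Q$-semialgebraic, by the Tarski--Seidenberg theorem. Take a description of it by finitely many nonzero polynomials with rational coefficients. Near a point where none of them vanishes, the set is either empty or contains an interval. So every element of $U^\pm_\Pat$ is a root of one of these polynomials.
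\end{proof}

We also need the curve selection lemma \cite[Prop.\,8.1.13]{BCR}.

\begin{fact}\label{fact:curve}
If $x$ lies in the closure of a semialgebraic set $A\subset\R^m$, then there is a real analytic path $\gamma:(-1,1)\to\R^m$ with $\gamma(0)=x$ and $\gamma(t)\in A$ for all $t>0$.
\end{fact}

\subsection{Proof of Theorem~\ref{thm:finite}}

Fix $k\geq 1$. Choose a nondecreasing function $m:(0,+\infty)\to\mathbb{N}$ such that, for all $R\leq 2r$, a closed ball of radius~$2R$ can be covered by $m(r)$ closed balls of radius~$R$. Set
$$\nu(r):=m(r)\binom{n+1+k}{k}.$$
Let $E_{n,k}$ be the set of $r>0$ such that $\cosh r\in U^+_\Pat\cup U^-_\Pat$ for some pattern~$\Pat$ with at most $k$ colors and with all wheels of length $\leq\nu(r)$. When $r$ ranges over a bounded interval, only finitely many patterns are involved. The first two assertions of the theorem therefore follow from Lemma~\ref{lem:critical}.

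For the third, let $r\notin E_{n,k}$ and let $X$ be an optimal $r$-packing or $r$-covering. Set $R:=2r$ for a packing and $R:=r$ for a covering. Suppose by contradiction that $\#\Dist_{2R}(X)\leq k$ with positive probability.

\smallskip
\noindent$\bullet$ \textbf{Reduction to a single pattern.}
The law of~$X$ is an average of ergodic $G$-invariant probability measures \cite{Var}. Almost all of them are $r$-packings (resp.\ $r$-coverings). Their intensities average to the optimal value, so almost all of them are optimal. Replacing $X$ by a suitable component, we may assume that $X$ is ergodic. The invariant random set $\Dist_{2R}(X)$ is then almost surely equal to a fixed set $\{\ell_1,\dots,\ell_j\}$ with $j\leq k$. Set $c:=(\cosh\ell_1,\dots,\cosh\ell_j)$.

The process $X$ is almost surely $R$-dense: by definition for a covering, and by Lemma~\ref{lem:saturated} for a packing. Let $\T$ be the invariant random triangulation of Section~\ref{subsec:delaunay}. By (D1), each edge has length $\ell_i$ for some~$i$, and we give it the color~$i$.

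A closed ball of radius~$R$ has diameter~$2R$, so by Lemma~\ref{lem:kdist} it contains at most $\binom{n+1+k}{k}$ points of~$X$. The link of an $(n-2)$-face~$e$ is a cycle whose vertices lie within distance $2R$ of a vertex of~$e$. Hence all wheels of~$\T$ have length $\leq\nu(r)$.

Let $\Pat$ be the pattern formed by the types and wheels that occur in~$\T$ with positive probability. Almost surely $\T$ follows $\Pat$ at~$c$. Every type and every wheel of~$\Pat$ is realized in an actual triangulation, so $c\in V_\Pat$. Moreover, $(\cosh r,c)$ belongs to $S^+_\Pat$ in the case of a packing, and to $S^-_\Pat$ in the case of a covering, by (D1).

\smallskip
\noindent$\bullet$ \textbf{The case of a packing.}
Since $r\notin E_{n,k}$, the point $(\cosh r,c)$ is not a local maximum of~$u$ on~$S^+_\Pat$. It therefore lies in the closure of $S^+_\Pat\cap\{u>\cosh r\}$. After rescaling the parameter, Fact~\ref{fact:curve} gives an analytic path $(\cosh r_t,c(t))_{t\in[0,1]}$ in~$S^+_\Pat$, starting at $(\cosh r,c)$, with $r_t>r$ for all $t>0$.

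Since $\Dist_{4r}(X)$ is a fixed finite set, there exists $\eta>0$ such that almost surely any two points of~$X$ are at distance either exactly $2r$ or at least $2r+\eta$. Choose $C>1$ with $(2r+\eta)/C>2r$. Apply Proposition~\ref{prop:deform} and fix $t\in(0,\varepsilon]$.

Let $x\neq y$ be points of~$X$. If $d(x,y)=2r$, then $[x,y]$ is an edge of~$\T$ by (D2), so $d(f_t(x),f_t(y))\geq 2r_t$. Otherwise $d(f_t(x),f_t(y))\geq(2r+\eta)/C$. By Proposition~\ref{prop:intensity}, the process $X_t$ is thus an $s$-packing of intensity $\lambda(X)$, where
$$s:=\min\Big(r_t,\frac{2r+\eta}{2C}\Big)>r.$$
Proposition~\ref{prop:slack}.(1) yields an $r$-packing of intensity $>\lambda(X)$, which contradicts the optimality of~$X$.

\smallskip
\noindent$\bullet$ \textbf{The case of a covering.}
In the same way we find an analytic path $(\cosh r_t,c(t))_{t\in[0,1]}$ in~$S^-_\Pat$, starting at $(\cosh r,c)$, with $0<r_t<r$ for all $t>0$. Apply Proposition~\ref{prop:deform} with $C=2$ and fix $t\in(0,\varepsilon]$. The simplices of $f_t(\T)$ cover~$\HH^n$, and the vertices of each lie in a closed ball of radius~$r_t$. By Lemma~\ref{lem:hull}, the set $f_t(X)$ is $r_t$-dense. By Proposition~\ref{prop:intensity}, the process $X_t$ is an $r_t$-covering of intensity~$\lambda(X)$. Proposition~\ref{prop:slack}.(2) yields an $r$-covering of intensity $<\lambda(X)$, which is again a contradiction. \qed

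\subsection{Proof of Theorems \ref{thm:periodic} and~\ref{thm:ilc}}

If $\cosh r$ is transcendental, then $r$ belongs to none of the sets~$E_{n,k}$. Applying Theorem~\ref{thm:finite} for every~$k$ gives Theorem~\ref{thm:ilc}. If $P$ is a finite union of orbits of a lattice, then $\Dist_L(P)$ is finite for all~$L$. So Theorem~\ref{thm:ilc} implies Theorem~\ref{thm:periodic}. \qed

\section{Examples}\label{sec:ex}

\subsection{Radii with an optimal periodic packing}\label{subsec:tight}

For an integer $q\geq 7$, the plane $\HH^2$ is tiled by equilateral triangles with angles $2\pi/q$. Their sides have length $2r_q$, where
$$\cosh r_q=\frac{1}{2\sin(\pi/q)}.$$
The vertices form a periodic $r_q$-packing. It attains the simplex bound of Fejes T\'oth and B\"or\"oczky \cite{Bor}, and is therefore optimal \cite{BR1}. Thus the hypothesis on~$r$ cannot be removed from Theorems \ref{thm:periodic} and~\ref{thm:ilc}, and the union of the sets $E_{2,k}$ is infinite.

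\subsection{The role of the curvature}

For $n=2$, Proposition~\ref{prop:intensity} reflects the Gauss--Bonnet formula. If the vertices of~$\T$ have mean degree~$\delta$, then there are $\delta/3$ triangles per vertex, and the mean area per vertex is $\pi\delta/3-2\pi$. This quantity does not involve the edge lengths.

In Euclidean space the analogue of Proposition~\ref{prop:intensity} is false: a homothety preserves all dihedral angles and changes the intensity. Accordingly, the Euclidean packing problem does not depend on the radius, and the hexagonal packing of the plane is optimal for every~$r$.

\begin{thebibliography}{Bow2}

\bibitem[BS]{BS} I. Benjamini, O. Schramm, \emph{Percolation in the hyperbolic plane}, J. Amer. Math. Soc.~14 (2001).

\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{In\'egalit\'es de Milnor--Wood g\'eom\'etriques}, Comment. Math. Helv.~82 (2007).

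\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[B\"or]{Bor} K. B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar.~32 (1978).

\bibitem[Bow1]{Bow1} L. Bowen, \emph{Periodicity and circle packings of the hyperbolic plane}, Geom. Dedicata~102 (2003).

\bibitem[Bow2]{Bow2} L. Bowen, \emph{On the existence of completely saturated packings and completely reduced coverings}, Geom. Dedicata~98 (2003).

\bibitem[BR1]{BR1} L. Bowen, C. Radin, \emph{Densest packing of equal spheres in hyperbolic space}, Discrete Comput. Geom.~29 (2003).

\bibitem[BR2]{BR2} L. Bowen, C. Radin, \emph{Optimally dense packings of hyperbolic space}, Geom. Dedicata~104 (2004).

\bibitem[DeB]{DeB} J. DeBlois, \emph{The Delaunay tessellation in hyperbolic space}, Math. Proc. Cambridge Philos. Soc.~164 (2018).

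\bibitem[GK]{GK} F. Gu\'eritaud, F. Kassel, \emph{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol.~21 (2017).

\bibitem[MM]{MM} G. A. Margulis, S. Mozes, \emph{Aperiodic tilings of the hyperbolic plane by convex polygons}, Israel J. Math.~107 (1998).

\bibitem[Mil]{Mil} J. Milnor, \emph{The Schl\"afli differential equality}, in \emph{Collected papers}, vol.~1, Publish or Perish, 1994.

\bibitem[Rad]{Rad} C. Radin, \emph{Orbits of orbs: sphere packing meets Penrose tilings}, Amer. Math. Monthly~111 (2004).

\bibitem[SW]{SW} L. Sadun, R. F. Williams, \emph{Tiling spaces are Cantor set fiber bundles}, Ergodic Theory Dynam. Systems~23 (2003).

\bibitem[Var]{Var} V. S. Varadarajan, \emph{Groups of automorphisms of Borel spaces}, Trans. Amer. Math. Soc.~109 (1963).

\end{thebibliography}

\end{document}
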